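# Large deviations of the extreme eigenvalues of random regular graphs and of polynomials in random permutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the adjacency matrix of a uniform regular graph on $N$ vertices, or any self-adjoint polynomial, with matrix coefficients, in independent uniform permutation matrices of size $N$. We prove that the nontrivial extreme eigenvalues, and more generally all the eigenvalues outside the limiting spectrum, satisfy a large deviation principle in the scale $\log N$. The rate is the least value of $|E|-|V|$ over the finite graphs which create the prescribed eigenvalues. We also find the leading constant of the deviation probabilities. The key fact is that, outside an event of probability $O(N^{-k-1})$, the matrix is a finite rank deformation, by $k$ transpositions, of a matrix without outliers.

## 1. Introduction

Large deviations of extreme eigenvalues were first understood for invariant ensembles, whose eigenvalues have an explicit density [BDG]. Benaych-Georges, Guionnet and Maïda [BGM] treated finite rank deformations by reading the outliers off a matrix of fixed size. They stressed that, away from the Gaussian case, even the form of the rate functions was unknown. Much has since been learned about matrices with independent entries, whether dense [GH, CDG] or sparse [BBG, AB], and recently about polynomials in Gaussian matrices [GHR].

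This article concerns the other classical family of random matrices: regular graphs and permutations. Friedman [Fr] proved that the second eigenvalue of a random regular graph sticks to the bulk; see also [Bor], and [HMY] for the fluctuations. Bordenave and Collins [BC] proved that no polynomial in random permutations has nontrivial outliers, with probability tending to one.

Less is known about the probability of an outlier. Friedman observed that small dense subgraphs, which he called tangles, create outliers with polynomially small probability, and he proved upper bounds of polynomial order. Friedman and Kohler [FK] studied random lifts of a regular graph. When the base graph is Ramanujan, they found, up to a constant factor, the probability that a new eigenvalue exceeds the edge by a small fixed amount. Chen, Garza-Vargas, Tropp and van Handel [CGTV] found the exponent of the whole upper tail for a sum of permutation matrices and their adjoints. These are the closest results known to us. They all concern the outermost eigenvalue of the adjacency matrix of a regular graph built from permutations or matchings.

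We show that tangles account for all outliers, to every polynomial order and for every polynomial. This covers lifts of arbitrary base graphs, signed and matrix weights, eigenvalues in the gaps of the spectrum, and the joint law of several eigenvalues. We also treat the uniform simple regular graph, whose rate function is quite different from that of the permutation model. In each case we obtain asymptotic equivalents and not only exponents.

As in [BGM], everything reduces to a finite rank deformation. Here the deformation is not part of the model, and the main task is to prove that it is there. We do so by a short moment computation, which draws on several earlier ideas:

- inclusion–exclusion over tangles, from [FK];
- the centering of permutation matrices, from [Bor];
- the counting of words whose path runs twice through each edge, from [Pu, CGTV];
- the reduction to positive coefficients by Haagerup's inequality, from [MS].

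## 2. Statement of the results

### 2.1. The models

*The permutation model.* Let $F_d$ be the free group on $s_1,\dots,s_d$, with $d\ge2$. Let $P=\sum_g a_g\otimes g$ be a finite sum, with $a_g\in M_D(\mathbb C)$ and $a_{g^{-1}}=a_g^*$. We encode a right action of $F_d$ on a set $V$ by the graph which has an edge labelled $i$ from $x$ to $xs_i$. On $\ell^2(V;\mathbb C^D)$ we consider the operator
$$(Xv)(x)=\sum_g a_g\,v(xg).$$
The random graph $\mathcal G_N$ is given by $d$ independent uniform permutations of $[N]$. Random lifts of any finite weighted graph are a special case.

*The regular graph model.* Here $\Delta\ge3$, $\Delta N$ is even, and $\mathcal G_N$ is uniform among the simple $\Delta$-regular graphs on $[N]$. The operator $X$ is the adjacency operator, and $D=1$.

A graph, finite or not, is called *full* if it is the graph of an action in the first model, or a simple $\Delta$-regular graph in the second. Subgraphs of full graphs are called *admissible*. A full graph $\mathcal G$ carries an operator $X_{\mathcal G}$, whose norm is at most $M:=\sum\|a_g\|$, respectively $M:=\Delta$. We write $\Sigma$ for the spectrum of this operator on the full tree, and $b=\max\Sigma$.

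Let $X_N^0$ be the restriction of $X_{\mathcal G_N}$ to the functions of zero sum, and let $\lambda_1^N\ge\lambda_2^N\ge\cdots$ be its eigenvalues. For a regular graph, $\lambda_1^N$ is thus the second adjacency eigenvalue.

### 2.2. The deformations

The *order* of a finite graph is
$$\operatorname{ord}\Gamma=|E|-|V|=\tfrac12\sum_x(\deg x-2).$$
A *tangle* is a finite graph, possibly empty or disconnected, in which all degrees are at least $2$ and no component is a cycle. The last formula shows that

> **(T)** the union of two tangles in a graph is a tangle, and if $\Gamma\subsetneq\Gamma'$ are tangles, then $\operatorname{ord}\Gamma<\operatorname{ord}\Gamma'$.

In the statements below, tangles are admissible and are counted up to isomorphism. The expected number of copies in $\mathcal G_N$ of a fixed admissible graph $\Gamma$ is
$$(w(\Gamma)+o(1))\,N^{-\operatorname{ord}\Gamma},\tag{1}$$
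where, in the two models respectively,
$$w(\Gamma)=\frac1{|\operatorname{Aut}\Gamma|},\qquad w(\Gamma)=\frac{\prod_x\Delta(\Delta-1)\cdots(\Delta-\deg x+1)}{\Delta^{|E|}\,|\operatorname{Aut}\Gamma|}.$$
This is immediate for permutations and classical for regular graphs [McK].

An admissible tangle $\Gamma$ extends uniquely to a full graph $\widehat\Gamma$ by attaching trees. We put $X_\Gamma=X_{\widehat\Gamma}$. We shall see that its spectrum outside $\Sigma$ is discrete.

For such an operator $Y$, let $\operatorname{Out}(Y)$ be the counting measure of its eigenvalues outside $\Sigma$, with multiplicities. It belongs to the space $\mathcal M$ of locally finite integer-valued measures on $[-M,M]\setminus\Sigma$, which we endow with the vague topology. We set $\mathcal S_{-1}=\emptyset$ and
$$\mathcal S_k=\{\operatorname{Out}(X_\Gamma):\ \Gamma\text{ a tangle},\ \operatorname{ord}\Gamma\le k\}.$$

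### 2.3. The main results

**Theorem 2.1.** *In both models, the sets $\mathcal S_k$ are compact. Let $k\ge0$, and let $A\subset\mathcal M$ be a Borel set whose closure does not meet $\mathcal S_{k-1}$. Then only finitely many tangles of order $k$ satisfy $\operatorname{Out}(X_\Gamma)\in\overline A$, and*
$$\sum_{\substack{\operatorname{ord}\Gamma=k\\ \operatorname{Out}(X_\Gamma)\in A^\circ}}\!\!w(\Gamma)\ \le\ \liminf_N N^k\,\mathbb P\big(\operatorname{Out}(X_N^0)\in A\big)\ \le\ \limsup_N N^k\,\mathbb P\big(\operatorname{Out}(X_N^0)\in A\big)\ \le\!\!\sum_{\substack{\operatorname{ord}\Gamma=k\\ \operatorname{Out}(X_\Gamma)\in\overline A}}\!\!w(\Gamma).$$
*In particular, $\operatorname{Out}(X_N^0)$ satisfies a large deviation principle (LDP) in the scale $\log N$, with good rate function*
$$I(\xi)=\min\{\operatorname{ord}\Gamma:\ \operatorname{Out}(X_\Gamma)=\xi\},\qquad\min\emptyset=+\infty .$$

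The case $k=0$ recovers the absence of outliers proved in [Fr, BC].

Let $\lambda_j(\Gamma)$ be the $j$-th largest eigenvalue of $X_\Gamma$ in $(b,\infty)$, or $b$ if there are fewer than $j$ such eigenvalues. Put $\Lambda_k=\max\{\lambda_1(\Gamma):\operatorname{ord}\Gamma\le k\}$.

**Corollary 2.2.**

1. *For every $m$, the vector $(\lambda_1^N,\dots,\lambda_m^N)$ satisfies an LDP in the scale $\log N$, with good rate function*
$$I_m(x)=\min\{\operatorname{ord}\Gamma:\ \lambda_j(\Gamma)=x_j\text{ for all }j\le m\}.$$
2. *The spectrum of $X_N^0$ satisfies an LDP in the same scale for the Hausdorff distance, with good rate function $S\mapsto\min\{\operatorname{ord}\Gamma:\Sigma\cup\operatorname{sp}X_\Gamma=S\}$.*
3. *Let $k\ge1$ and $\Lambda_{k-1}<x<\Lambda_k$. If $x\ne\lambda_1(\Gamma)$ for every tangle of order $k$, then*
$$\mathbb P(\lambda_1^N>x)\sim N^{-k}\sum_{\operatorname{ord}\Gamma=k,\ \lambda_1(\Gamma)>x}w(\Gamma).$$

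Since $\mathcal G_N$ is itself a tangle, the event $\{\lambda_1^N>x\}$ is empty when $x\ge\sup_k\Lambda_k$. Hence $\log N$ is the only scale of the upper deviations. Deviations below $b$ are smaller than any power of $N$, and we do not compute their rate.

### 2.4. The case of regular graphs

Let $A_\Gamma$ and $D_\Gamma$ be the adjacency and degree matrices of $\Gamma$.

**Corollary 2.3.** *In the regular graph model, the outliers of $X_\Gamma$ are the numbers $\mu+(\Delta-1)/\mu$, where $\mu$ is real, $|\mu|>\sqrt{\Delta-1}$ and*
$$\det\big(\mu^2-\mu A_\Gamma+D_\Gamma-1\big)=0.\tag{2}$$
*If $x=\mu+(\Delta-1)/\mu$ with $\sqrt{\Delta-1}<\mu<\Delta-1$, the exponent $k(x)=\min\{\operatorname{ord}\Gamma:\lambda_1(\Gamma)>x\}$ satisfies*
$$\tfrac12(\mu^2-\mu-2)\le k(x)\le\tfrac12(\mu^2+3\mu).$$
*For cubic graphs, $\mathbb P(\lambda_1^N>x)\sim\frac{20}{3N}$ for every fixed $x>2\sqrt2$ close enough to $2\sqrt2$, and $\mathbb P(\lambda_1^N>x)\sim\frac4{3N}$ for $2.829\le x\le2.835$.*

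For the $\Delta$-regular multigraph built from $\Delta/2$ permutations, the exponent is $\mu/2+O(1)$ by [CGTV]. The two models have the same limiting spectrum, but one rate is linear in $\mu$ and the other quadratic.

## 3. Scheme of the proofs

To treat both models at once, we use an auxiliary one. Let $H$ be a finite group, $d\ge1$, $G=F_d*H$, $\Omega=[N]\times H$ and $n=|\Omega|$. The group $H$ acts on $\Omega$ by right multiplication on the second coordinate. The generators $s_i$ act by independent uniform permutations $\sigma_i$ of $\Omega$.

Let $\pi_\sigma$ be the resulting representation of $G$ on $\ell^2(\Omega)$, and $\pi_\sigma^0$ its restriction to the functions of zero sum. Let $\pi_\infty$ be the regular representation. The next theorem is the heart of the paper.

**Theorem 3.1.** *Let $P\in M_D(\mathbb C)\otimes\mathbb C[G]$, $\varepsilon>0$ and $k\ge0$. With probability $1-O(N^{-k-1})$, one can multiply the $\sigma_i$ by at most $k$ transpositions in all, so that the resulting family $\sigma'$ satisfies*
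$$\|\pi^0_{\sigma'}(P)\|\le\|\pi_\infty(P)\|+\varepsilon .$$

We call the first coordinate of a point of $\Omega$ its *site*. A *potential edge* is a triple $e=(i,\omega,\omega')\in[d]\times\Omega^2$. It joins the sites of $\omega$ and $\omega'$, and its two *ends* are $(i,+,\omega)$ and $(i,-,\omega')$. It is *present* if $\omega\sigma_i=\omega'$, and $\mathbf 1_e$ is the indicator of this event. The present edges form a graph $\mathcal G(\sigma)$ on $[N]$, of degree $2d|H|$.

An *$L$-tangle* is a nonempty connected tangle with at most $L$ edges. A graph is *$L$-sparse* if it contains no $L$-tangle. Theorem 3.1 follows from the next statement, in which $L$ does not depend on $N$.

**Proposition 3.2.** *For all $P$, $\varepsilon>0$ and $k$, there is $L$ such that, for large $N$,*
$$\mathbb P\big(\mathcal G(\sigma)\text{ is }L\text{-sparse and }\|\pi_\sigma^0(P)\|>\|\pi_\infty(P)\|+\varepsilon\big)\le N^{-k}.$$

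We prove it in Section 4 by expanding a trace over $G$. Most words contribute less than any fixed power of $1/N$, even after multiplication by the indicator of sparseness. The other words are so few that the trivial bound suffices.

In Section 5 we remove the tangles by transpositions and deduce that a delocalized vector cannot carry an outlier. Section 6 identifies the outliers with those of a tangle and proves the large deviation estimates. Section 7 deals with regular graphs. Four elementary lemmas are gathered in the Appendix.

## 4. The norm in the absence of small tangles

### 4.1. Words and walks

Every $g\in G$ has a unique normal form
$$g=h_0t_1h_1\cdots t_\ell h_\ell,\qquad h_j\in H,\quad t_j\in\{s_1^{\pm1},\dots,s_d^{\pm1}\},$$
in which $t_{j+1}\ne t_j^{-1}$ whenever $h_j=1$. We put $|g|=\ell$ and $G_r=\{g:|g|\le r\}$. The cosets $gH$, with edges joining $gH$ to $gs_iH$, form a tree in which $gH$ is at distance $|g|$ from $H$.

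A *$g$-walk* is a sequence $\gamma=(\omega_j,\omega_j')_{1\le j\le\ell}$ in $\Omega^2$ such that $\omega_{j+1}=\omega_j'h_j$ for $j<\ell$. If $t_j=s_i$, step $j$ runs forward along $e_j=(i,\omega_j,\omega_j')$. If $t_j=s_i^{-1}$, it runs backward along $e_j=(i,\omega_j',\omega_j)$.

By the condition on normal forms, each step after the first leaves its site by an end different from the end of arrival. In particular, $\gamma$ is non-backtracking. It is *closed* if $\omega_1=\omega_\ell'h_\ell h_0$.

Put
$$W(\gamma)=\prod_j\Big(\mathbf 1_{e_j}-\frac1n\Big),\qquad W^+(\gamma)=\prod_j\Big(\mathbf 1_{e_j}+\frac1n\Big).$$
Subtracting $1/n$ from the entries of a permutation matrix removes its action on the constants. So, for $\ell\ge1$ and every $\sigma$,
$$\chi(g):=\operatorname{Tr}\pi_\sigma^0(g)=\sum_{\gamma\text{ closed}}W(\gamma),\qquad\sum_{\text{all }\gamma}W^+(\gamma)=n2^\ell.\tag{3}$$

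**Definition.** The element $g$ is *$(K,K',L)$-exceptional* if $|g|=0$, or if there are a $g$-walk (for some $N$) and a set $B$ of at most $K'$ times with the following properties:

- the edges $e_j$, $j\notin B$, form an $L$-sparse graph of cycle rank at most $K$;
- each of these edges is traversed at least twice at times outside $B$.

### 4.2. Words which are not exceptional

In the next lemma, it is essential that $K$ does not depend on $L$.

**Lemma 4.1.** *Let $A,k'>0$ and $K=\lceil A+k'\rceil+2$. For every $L$ there is $K'$ with the following property. For large $N$, every $g$ with $|g|\le A\log N$ which is not $(K,K',L)$-exceptional satisfies*
$$\big|\mathbb E\big[\mathbf 1_{\{\mathcal G(\sigma)\text{ is }L\text{-sparse}\}}\,\chi(g)\big]\big|\le N^{-k'}.$$

*Proof.* Put $\ell=|g|$, $J=2^{KL}$, $K_1=2JL+2dK$ and $K'=K_1+10K+2$. Call an edge of $\gamma$ *lonely* if it is traversed once and shares no end with another edge of $\gamma$. We split the first sum in (3) according to the number of lonely edges. Since $n2^\ell\le|H|N^{1+A}$, it suffices to bound each part by $Cn2^\ell(\log^2N/N)^K$.

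*Step 1: walks with more than $K_1$ lonely edges.* Let $Z$ be the number of $L$-tangles in $\mathcal G(\sigma)$. Bonferroni's inequalities give
$$\Big|\mathbf 1_{Z=0}-\sum_{j=0}^J(-1)^j\binom Zj\Big|\le\binom Z{J+1}.\tag{4}$$
By (T), a union of $L$-tangles of order less than $K$ is the union of fewer than $K$ of them. It therefore has at most $KL$ edges, and contains at most $J$ distinct $L$-tangles. Lemma 8.1 then gives
$$\mathbb E\binom Z{J+1}=O(N^{-K}),\qquad\mathbb E\binom Zj=O(1)\quad(j\le J).$$
By (3), the error term in (4) contributes $O(n2^\ell N^{-K})$.

For $j\le J$, the variable $\binom Zj$ is a sum of indicators $\mathbf 1_T$, each expressing that a set $T$ of at most $JL$ potential edges is present. Fix $T$ and $\gamma$. At most $2JL$ lonely edges share an end with $T$. We can thus choose $2K$ lonely edges which have the same label $i$ and share no end with $T$.

Expand all the other factors of $\mathbf 1_TW(\gamma)$. Each term is $\pm n^{-u}\mathbf 1_S\prod(\mathbf 1_e-1/n)$, where the product is over the chosen edges and the set $S$ shares no end with them. The same expansion holds for $\mathbf 1_TW^+(\gamma)$, with all signs positive.

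Suppose that $S$ is present with positive probability, and let $a\le\ell+JL$ be the number of its edges with label $i$. By Lemma 8.2,
$$\mathbb E\Big[\prod\Big(\mathbf 1_e-\frac1n\Big)\,\Big|\,S\text{ present}\Big]=n^{-2K}\sum_{j=0}^{2K}(-1)^j\binom{2K}j\prod_{c=0}^{j-1}\frac1{1-(a+c)/n}=O\Big(n^{-2K}\Big(\frac{\log N}N\Big)^K\Big).$$
On the other hand, $\prod(\mathbf 1_e+1/n)\ge n^{-2K}$. Therefore
$$|\mathbb E[\mathbf 1_TW(\gamma)]|\le C(\log N/N)^K\,\mathbb E[\mathbf 1_TW^+(\gamma)].$$
We sum over $\gamma$ using (3), and then over $T$ using $\mathbb E\binom Zj=O(1)$. This gives the required bound.

*Step 2: walks with at most $K_1$ lonely edges.* Here we use $|W|\le W^+$. Given $\sigma$, the weights $W^+/(n2^\ell)$ are the law of a random $g$-walk. It starts at a uniform point. At each step, with equal probabilities, it either follows the present edge (a *true step*) or chooses $\omega'_j$ uniformly (a *jump*).

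Reveal $\sigma$ along the true steps. Call a step a *collision* if it lands on a site already visited and is either a jump, or a true step along an edge not used by an earlier true step. Given the past, a collision has probability at most $|H|(\ell+1)/(n-\ell)$. So the probability of at least $K$ collisions is at most $(C\ell^2/N)^K$.

It remains to show that no other walk contributes. Suppose that $\mathcal G(\sigma)$ is $L$-sparse, and that $\gamma$ is closed, has at most $K_1$ lonely edges and has fewer than $K$ collisions. We prove that $g$ is then exceptional, contrary to our assumption.

Only collisions increase the cycle rank, so the graph of $\gamma$ has cycle rank less than $K$. Only the initial site can have degree $1$. Hence the degrees which are at least $3$ add up to at most $6K$. If two edges share an end, the site of this end is the initial site or has degree at least $3$. Thus at most $K_1+6K+2$ edges are traversed exactly once.

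Now consider an edge traversed at least twice, and $q\ge1$ times by a jump. It accounts for at least $q/2$ collisions. Indeed, every jump along it is a collision, except possibly its first traversal. If that first traversal is the only jump, then the second traversal is a collision. So there are at most $2K$ jumps along edges traversed more than once.

Let $B$ consist of the jumps, and of the true steps along edges used by exactly one true step. Then $|B|\le K_1+6K+2+4K=K'$. The edges used outside $B$ are present, so they form an $L$-sparse graph. This graph has cycle rank less than $K$, and each of its edges is used twice outside $B$. $\square$

### 4.3. Exceptional words

**Lemma 4.2.** *Let $Q:G\to\mathbb R_+$ be nonzero and supported in $G_r$, and put $\rho=\|\pi_\infty(Q)\|$. Let $K\ge1$ and $\beta=\lfloor L/3\rfloor\ge1$. There is $C=C(Q,K,K',L)$ such that, for all $m\ge1$,*
$$\sum_{g\ (K,K',L)\text{-exceptional}}Q^{*m}(g)\le Cm^C\rho^m(42K\beta)^{rm/\beta}.$$

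*Proof. Step 1: a multiplicative bound.* Define
$$F(g)=\sum_{t=0}^m\ \sum_{c,c'\in G_r}\rho^{-t}Q^{*t}(c^{-1}gc').$$
Since $\|Q^{*t}\|_2\le\rho^t$, we have $\|F\|_\infty\le\|F\|_2\le Cm$. We claim that
$$Q^{*m}(g_1\cdots g_u)\le\rho^mF(g_1)\cdots F(g_u)\qquad\text{if }|g_1\cdots g_u|=|g_1|+\dots+|g_u|.\tag{5}$$
The left side is a sum over sequences $1=y_0,\dots,y_m=g_1\cdots g_u$, whose steps have length at most $r$. The vertices $g_1\cdots g_jH$ lie, in this order, on the geodesic of the tree from $y_0H$ to $y_mH$. So there are times $0=\tau_0\le\dots\le\tau_u=m$ such that $y_{\tau_j}\in g_1\cdots g_jG_r$. Summing over these times and positions gives (5).

*Step 2: counting shapes.* Only elements with $|g|\le rm$ matter, and those with $|g|=0$ are covered by (5). For each of the others, choose a walk and a set $B$ as in the definition. Let $\Gamma$ be the graph of the edges used outside $B$. It is covered by at most $K'+1$ non-backtracking *pieces* of the walk. The *shape* of $g$ consists of $|g|$, the set $B$, and the unlabelled graph $\Gamma$ with these pieces, up to isomorphism.

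Call a vertex *special* if it has degree at least $3$ or is an endpoint of a piece. Every vertex of degree $1$ is special. As the cycle rank is at most $K$, the special vertices cut $\Gamma$ into a bounded number $u$ of paths, which we call *chains*. There are thus at most $Cm^C$ choices for $|g|$, $B$, $\Gamma$ and the endpoints of the pieces.

A non-backtracking walk which leaves the $2$-core of $\Gamma$ cannot return to it. Each piece is therefore determined by its endpoints and by the part it spends in the $2$-core. By Lemma 8.3, the number of shapes is at most
$$Cm^C(42K\beta)^{rm/\beta}.$$

*Step 3: summing over a shape.* Orient each chain $c$, and let $v_c\in G$ be the word read along it, from its first letter $t$ to its last. Every piece is a concatenation of whole chains. Every traversal of $c$ reads $v_c$ or $v_c^{-1}$, and there are at least two traversals.

Given the shape, $g$ is determined by the words $v_c$ and a bounded amount of further data. These data are:

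- the $H$-coordinates of the two extreme ends of each chain, which fix the letters read between consecutive chains;
- the letters of the steps in $B$ and the letters of $H$ adjacent to them;
- the letters $h_0$ and $h_\ell$.

Fix these data, and select two traversals of each chain. They cut $g$ into $4u+1$ factors whose lengths add up to $|g|$. By (5),
$$Q^{*m}(g)\le\rho^m\|F\|_\infty^{2u+1}\prod_c\big(F(v_c)+F(v_c^{-1})\big)^2.$$
The sum of the right side over all $(v_c)\in G^u$ is at most $\rho^m(Cm)^{4u+1}$. $\square$

### 4.4. Proof of Proposition 3.2

We may assume that $\|\pi_\infty(P)\|=1$. The group $G$ is virtually free, so it has the rapid decay property [Ha, Jo]: there are $C,c$ such that
$$\|\pi_\infty(f)\|\le C(1+r)^c\|f\|_2\qquad\text{for all }f:G\to\mathbb C\text{ supported in }G_r.$$

Let $Q(g)$ be the norm of the coefficient of $g$ in $P_q=(P^*P)^q$. Then $\|Q\|_2^2\le D$, and $Q$ is supported in $G_r$ with $r=O(q)$. So $\rho=\|\pi_\infty(Q)\|$ grows at most polynomially in $q$. We fix the parameters in the following order.

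1. Choose $q$ such that $\rho\le\Theta^{1/4}$, where $\Theta=(1+\varepsilon)^{2q}$.
2. Put $m=\lceil2(k+2)\log N/\log\Theta\rceil$. Choose $A,k'$ such that $rm\le A\log N$ and $\|Q\|_1^m\le N^{k'}$ for large $N$.
3. Take $K$ from Lemma 4.1, and then $L$ so large that $(42K\beta)^{r/\beta}\le\Theta^{1/4}$.
4. Take $K'$ from Lemma 4.1.

The coefficient of $g$ in $P_q^m$ has norm at most $Q^{*m}(g)$. We use $|\chi(g)|\le n$ and Lemma 4.2 for the exceptional words, and Lemma 4.1 for the others. This yields
$$\mathbb E\big[\mathbf 1_{\{L\text{-sparse}\}}\operatorname{Tr}\pi_\sigma^0(P_q)^m\big]\le Dn\,Cm^C\Theta^{m/2}+D.$$
The trace is nonnegative, and it exceeds $\Theta^m$ when $\|\pi^0_\sigma(P)\|>1+\varepsilon$. Since $\Theta^{m/2}\ge N^{k+2}$, Markov's inequality concludes the proof. $\square$

## 5. Reduction to a finite rank deformation

### 5.1. Proof of Theorem 3.1

Take $L$ from Proposition 3.2 with exponent $3k+1$, and let $\mathcal B$ be the event in that proposition. There are $O(N^{2k})$ ways to multiply by at most $k$ transpositions, and each preserves the law of $\sigma$. So, with probability $1-O(N^{-k-1})$, none of them leads into $\mathcal B$. It remains to find one which makes the graph $L$-sparse.

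Let $T$ be the union of all the $L$-tangles of $\mathcal G(\sigma)$. If $\operatorname{ord}T>k$, then by (T) some union of at most $k+1$ of them already has order greater than $k$. By Lemma 8.1, this has probability $O(N^{-k-1})$.

Assume therefore that $\operatorname{ord}T\le k$. By (T), deleting an edge of $T$ lowers the order of the union of the remaining $L$-tangles. Hence there is a set $E_0$ of at most $k$ edges whose deletion leaves an $L$-sparse graph.

For each $e=(i,\omega,\omega\sigma_i)\in E_0$, choose a partner $e'=(i,\eta,\eta\sigma_i)$. We require that the $(L+1)$-neighbourhoods of the partners be pairwise disjoint trees which do not meet $E_0$. By Lemma 8.1, this is possible with probability $1-O(N^{-k-1})$. Replace $e,e'$ by $(i,\omega,\eta\sigma_i)$ and $(i,\eta,\omega\sigma_i)$. Each replacement is a multiplication by one transposition.

Suppose that the new graph contains an $L$-tangle $T'$. It must contain a new edge, and hence an endpoint $y$ of some partner. Remove the new edges from $T'$, and consider the component of $y$. By the choice of the partners, it is a tree, attached to the rest of $T'$ by a single new edge. So $T'$ has a vertex of degree $1$, which is impossible. $\square$

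### 5.2. Delocalized vectors

We return to the two models of Section 2.

**Corollary 5.1.** *Let $\varphi$ be a real polynomial, $\varepsilon>0$ and $k\ge0$. There is $C$ such that, with probability $1-O(N^{-k-1})$, every $v$ of zero sum satisfies*
$$\|\varphi(X_N^0)v\|_2\le\big(\max_\Sigma|\varphi|+\varepsilon\big)\|v\|_2+C\|v\|_\infty .$$

*Proof.* In Theorem 3.1, the matrix $\pi_\sigma(P)-\pi_{\sigma'}(P)$ has bounded norm and a bounded number of nonzero columns. So it maps $v$ to a vector of norm at most $C\|v\|_\infty$. For the permutation model, we take $H$ trivial and apply this to $\varphi(P)$.

For regular graphs, take $d=1$ and $H$ cyclic of order $\operatorname{lcm}(2,\Delta)$. Choose the number of sites so that $|\Omega|=\Delta N$. Let $H_\Delta\subset H$ be the subgroup of order $\Delta$, and $\iota\in H$ the element of order $2$.

We view the points of $\Omega$ as half-edges and the orbits of $H_\Delta$ as vertices. The element $\tau=s_1\iota s_1^{-1}$ acts as a uniform perfect matching. This is the configuration model. It is simple with probability bounded away from zero, and is then uniform [Bol].

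Put $p=\Delta^{-1}\sum_{h\in H_\Delta}h$. On the range of $p$, which consists of the functions of the vertex, $\Delta\,p\tau p$ acts as the adjacency operator. Moreover, $H_\Delta$ and $\tau$ generate the free product $\mathbb Z_\Delta*\mathbb Z_2$. In the regular representation, the corresponding graph is therefore a disjoint union of $\Delta$-regular trees. It suffices to apply Theorem 3.1 to $p\,\varphi(\Delta\,p\tau p)\,p$, and to condition on simplicity. $\square$

## 6. Large deviations for the outliers

### 6.1. A deterministic lemma

**Lemma 6.1.** *Let $\mathcal G_j$ be full graphs, and let $Y_j$ be self-adjoint operators on $\ell^2(\mathcal G_j;\mathbb C^D)$ of norm at most $M$. Assume the following.*

- *(a) $\|(Y_j-X_{\mathcal G_j})v\|_2\to0$, uniformly over the unit vectors $v$ supported at one vertex.*
- *(b) For every continuous $f$ vanishing on $\Sigma$,*
$$\lim_{\delta\downarrow0}\ \limsup_j\ \sup\{\|f(Y_j)v\|_2:\ \|v\|_2\le1,\ \|v\|_\infty\le\delta\}=0.$$
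- *(c) For every $L$ and all large $j$, the tangles of $\mathcal G_j$ with at most $L$ edges have order at most $k$.*

*Let $\Gamma$ have maximal order among the tangles which embed in infinitely many $\mathcal G_j$. Then $\operatorname{Out}(Y_j)\to\operatorname{Out}(X_\Gamma)$ along these indices.*

*Proof.* Fix a copy of $\Gamma$ in each of these graphs, and let $V_R$ be its $R$-neighbourhood. By (T) and maximality, for every $L$ and all large $j$, this copy contains every tangle of $\mathcal G_j$ with at most $L$ edges. This has two consequences.

First, for each $R$ and large $j$, the graph induced on $V_R$ is the same as in $\widehat\Gamma$. Otherwise one could add to $\Gamma$ a short path with both ends on $\Gamma$, or a short path leading to a short cycle. Second, if the distance from $x_j$ to $\Gamma$ tends to infinity, every local limit of $(\mathcal G_j,x_j)$ has at most one cycle.

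By (a) and polynomial approximation, local convergence of the graphs implies convergence of the corresponding entries of $f(Y_j)$, for every continuous $f$. Let $f$ be real and vanish near $\Sigma$. We claim that
$$\lim_{R\to\infty}\limsup_j\|f(Y_j)\mathbf 1_{V_R^c}\|=0.\tag{6}$$
If not, then along a subsequence there are unit vectors $v_j$, supported at a distance from $\Gamma$ which tends to infinity, such that $\|f(Y_j)v_j\|_2\ge\eta>0$. By (b), we can fix $\delta$ so that the entries of $v_j$ of norm at most $\delta$ contribute at most $\eta/2$ for large $j$.

There are at most $\delta^{-2}$ other entries. The image under $f(Y_j)$ of each of them tends to zero. Indeed, by Lemma 8.4(2), the operator $f^2(X)$ vanishes on every local limit with at most one cycle. This contradiction proves (6).

Apply (6) to a function which vanishes near $\Sigma$ and equals $1$ on the support of $f$. For some $R_0$ and all large $j$, no nonzero vector in the range of $f(Y_j)$ can then vanish on $V_{R_0}$. So the rank of $f(Y_j)$ is bounded. With (6), this gives
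$$\lim_{R\to\infty}\limsup_j\big|\operatorname{Tr}f(Y_j)-\operatorname{Tr}\mathbf 1_{V_R}f(Y_j)\big|=0.$$

By Lemma 8.4(1), all of this applies to the constant sequence $(\widehat\Gamma,X_\Gamma)$. In particular, $f(X_\Gamma)$ has finite rank, so the spectrum of $X_\Gamma$ outside $\Sigma$ is discrete. Finally, $\operatorname{Tr}\mathbf 1_{V_R}f(Y_j)\to\operatorname{Tr}\mathbf 1_{V_R}f(X_\Gamma)$ for each $R$. Hence $\operatorname{Tr}f(Y_j)\to\operatorname{Tr}f(X_\Gamma)$. $\square$

### 6.2. Proof of Theorem 2.1

*Compactness and finiteness.* Let $\Gamma_j$ be pairwise non-isomorphic tangles of order at most $k$. Every tangle of $\widehat\Gamma_j$ lies in $\Gamma_j$. By Lemma 8.4(1), we can therefore apply Lemma 6.1 to $(\widehat\Gamma_j,X_{\Gamma_j})$.

The tangle $\Gamma$ that it provides is strictly contained in infinitely many $\Gamma_j$, so $\operatorname{ord}\Gamma\le k-1$. Thus a subsequence of $\operatorname{Out}(X_{\Gamma_j})$ converges to a point of $\mathcal S_{k-1}$. This proves both the compactness of $\mathcal S_k$ and the finiteness assertion.

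*A good event.* Consider the events of Corollary 5.1, for rational $\varphi$ and $\varepsilon$. Consider also, for each $L$, the event that $\mathcal G_N$ has no tangle with at most $L$ edges and order greater than $k$. Each of these countably many events fails with probability $O(N^{-k-1})$. Enumerate them, and let $\mathcal E_N$ be the intersection of the first $j_N$. If $j_N\to\infty$ slowly enough, then
$$\mathbb P(\mathcal E_N^c)=o(N^{-k}).$$

Let $Y_N$ be equal to $X_N^0$ on the functions of zero sum, and to $b$ times the identity on the constants. Then $\operatorname{Out}(Y_N)=\operatorname{Out}(X_N^0)$.

Every sequence of graphs taken in the events $\mathcal E_N$ satisfies the hypotheses of Lemma 6.1. Property (c) is built into $\mathcal E_N$. For (a) and (b), note that the projection onto the constants of a unit vector has supremum norm at most $N^{-1/2}$. Its Euclidean norm is also at most $N^{-1/2}$ if the vector is supported at one vertex, which gives (a). Property (b) then follows from Corollary 5.1 by polynomial approximation of $f$.

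*Upper bound.* Let $\Gamma_1,\dots,\Gamma_u$ be the tangles of order $k$ with $\operatorname{Out}(X_{\Gamma_i})\in\overline A$. We claim that for large $N$, every graph in $\mathcal E_N$ with $\operatorname{Out}(X_N^0)\in A$ contains one of them.

Otherwise, apply Lemma 6.1 to a sequence of counterexamples. It provides a tangle $\Gamma$, contained in infinitely many of them, with $\operatorname{ord}\Gamma\le k$ and $\operatorname{Out}(X_\Gamma)\in\overline A$. Since $\overline A\cap\mathcal S_{k-1}=\emptyset$, this tangle is one of the $\Gamma_i$, a contradiction. The upper bound now follows from (1).

*Lower bound.* Keep only those $\Gamma_i$ for which $\operatorname{Out}(X_{\Gamma_i})\in A^\circ$, and let $Z$ be their total number of copies in $\mathcal G_N$. By Lemma 6.1, for large $N$, the event $\mathcal E_N\cap\{Z\ge1\}$ implies $\operatorname{Out}(X_N^0)\in A$. Indeed, a tangle of order $k$ is automatically of maximal order.

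By (T), the union of two distinct tangles of order $k$ has order greater than $k$. So $\mathbb E\,Z(Z-1)=O(N^{-k-1})$. We conclude with (1) and the inequality $\mathbb P(Z\ge1)\ge\mathbb EZ-\mathbb E\,Z(Z-1)$.

*The LDP.* The level sets of $I$ are the compact sets $\mathcal S_k$. A closed set on which $I\ge k$ has probability $O(N^{-k})$ by the upper bound. If $I$ has finite minimum $k$ on an open set, we apply the lower bound to a small ball around a minimizer. This shows that the set has probability at least $cN^{-k}$. $\square$

### 6.3. Proof of Corollary 2.2

The $j$-th largest atom above $b$, taken to be $b$ if there is none, is a continuous function on $\mathcal M$. So is $\xi\mapsto\Sigma\cup\operatorname{supp}\xi$. The contraction principle gives the announced LDPs for $(\max(\lambda_j^N,b))_{j\le m}$ and for $\Sigma\cup\operatorname{sp}X_N^0$. Assertion (3) follows by applying Theorem 2.1 to the set of measures having an atom above $x$.

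It remains to remove $b$ and $\Sigma$. Every $x\in\Sigma$ has finitely supported approximate eigenvectors on the tree. By Lemma 8.1, outside an event smaller than any power of $N$, we can place $m+D$ copies of such a vector far apart in $\mathcal G_N$. The constants have dimension $D$, so $X_N^0$ then has at least $m$ eigenvalues within $\varepsilon$ of $x$.

We apply this to $x=b$ and to a finite $\varepsilon$-net of $\Sigma$. It shows that the original and the modified variables are exponentially equivalent in the scale $\log N$. They thus satisfy the same LDP [DZ, Theorem 4.2.13]. $\square$

## 7. Application to random regular graphs

We prove Corollary 2.3. Write $\lambda\notin\Sigma$ as $\lambda=\mu+(\Delta-1)/\mu$, with $|\mu|>\sqrt{\Delta-1}$.

The adjacency operator of each tree attached to $\Gamma$ has norm at most $2\sqrt{\Delta-1}$. On such a tree, an $\ell^2$ eigenvector is therefore determined by its value at the vertex of attachment, and it is divided by $\mu$ at each step. The eigenvalue equation on $\Gamma$ becomes
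$$A_\Gamma v+\mu^{-1}(\Delta-D_\Gamma)v=\lambda v,$$
which gives (2). This is Ihara's determinant, whose largest root is the Perron eigenvalue of the non-backtracking matrix of $\Gamma$.

Let $\mu'>0$ be a root of (2). Pairing the equation with a null vector shows that $\mu'$ is at most the largest eigenvalue $\alpha$ of $A_\Gamma$. Since $\Gamma$ is simple and its degrees are at least $2$, the row sum of $A_\Gamma^2-A_\Gamma$ at a vertex $x$ is
$$\deg x+\sum_{y\sim x}(\deg y-2)\le2\operatorname{ord}\Gamma+2.$$
Pairing with a nonnegative eigenvector gives $\alpha^2-\alpha\le2\operatorname{ord}\Gamma+2$, an inequality due to [HSF]. The lower bound on $k(x)$ follows.

For the upper bound, take the complete graph on $j=\lfloor\mu\rfloor+3\le\Delta+1$ vertices. Its order is $j(j-3)/2$, and (2) has the root $j-2>\mu$.

For $\Delta=3$, there are two families of tangles of order one. The first consists of three paths, of lengths $l_1,l_2,l_3$, joining two vertices. The second consists of two cycles, of lengths $l_1,l_2\ge3$, joined by a path of length $l_3$. Their Perron eigenvalues solve, respectively,
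$$\sum_{i=1}^3\frac1{1+\mu^{l_i}}=1,\qquad(\mu^{l_1}-1)(\mu^{l_2}-1)\mu^{2l_3}=4 .$$
Among simple graphs, only two give $\mu>\sqrt2$. They belong to the first family, with lengths $(1,2,2)$ and $(1,2,3)$. Their eigenvalues $\mu+2/\mu$ are approximately $2.8360$ and $2.8285$, and their weights are $4/3$ and $16/3$. Corollary 2.2(3) concludes the proof. $\square$

## 8. Appendix

**Lemma 8.1.** *Fix $L,R$ and $k\ge0$. The following hold in the two models and in the auxiliary model.*

1. *The expected number of subgraphs with at most $L$ edges, no isolated vertex and order at least $k$ is $O(N^{-k})$.*
2. *With probability $1-O(N^{-k})$, the ball of radius $R$ around all but $O(\sqrt N)$ vertices is a tree.*

*Proof.* For the two models, the first assertion follows from (1). In the auxiliary model, there are $O(N^v)$ sets of $a\le L$ potential edges spanning $v$ sites, and each is present with probability $O(N^{-a})$.

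A union of cycles has nonnegative order. By the first assertion, all moments of the number of cycles of length at most $2R+1$ are therefore bounded. This number exceeds $\sqrt N$ with probability $O(N^{-k})$. Since the degrees are bounded, the second assertion follows. $\square$

**Lemma 8.2.** *If $a\ge0$ and $a+2K\le n/2$, then*
$$\Big|\sum_{j=0}^{2K}(-1)^j\binom{2K}j\prod_{c=0}^{j-1}\frac1{1-(a+c)/n}\Big|\le C_K\Big(\frac{a+2K}n\Big)^K.$$

*Proof.* The coefficient of $n^{-u}$ in the product is the complete symmetric polynomial $h_u(a,\dots,a+j-1)$. Expressing it through power sums shows that it is a polynomial in $j$ of degree at most $2u$. The alternating sum annihilates it when $u<K$. For $u\ge K$, we bound it by $\binom{u+2K}u(a+2K)^u$ and sum over $u$. $\square$

**Lemma 8.3.** *Consider a finite $L$-sparse graph, with degrees at least $2$ and cycle rank at most $K$. Let $\beta=\lfloor L/3\rfloor\ge1$. At most $(42K\beta)^{\lceil t/\beta\rceil}$ non-backtracking walks of length $t$ start from a given vertex.*

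*Proof.* It suffices to treat $1\le t\le\beta$. The graph is a union of at most $3K$ paths or cycles whose inner vertices have degree $2$. Each of them contains at most $4\beta+3$ vertices within distance $\beta$ of the starting point. So there are at most $21K\beta$ possible endpoints.

Three distinct walks of length $t$ with the same endpoints would span a connected graph with at most $L$ edges, and hence with at most one cycle. In such a graph, at most two non-backtracking walks of a given length join two given vertices. So there are at most two walks for each endpoint. $\square$

**Lemma 8.4.** *Let $\varphi$ be a real polynomial.*

1. *There is $C=C(\varphi,k)$ such that, for every admissible tangle of order at most $k$,*
$$\|\varphi(X_\Gamma)v\|_2\le\max_\Sigma|\varphi|\,\|v\|_2+C\|v\|_\infty .$$
2. *If $\mathcal G$ is a connected full graph with at most one cycle, then $\operatorname{sp}X_{\mathcal G}\subset\Sigma$.*

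*Proof.* (1) The graph $\widehat\Gamma$ becomes a forest after the deletion of at most $2k$ edges. Set $v$ equal to zero at the vertices whose distance to these edges is at most the range of $\varphi(X)$. This changes $v$ by at most $C\|v\|_\infty$ in norm. On the modified vector, $\varphi(X_\Gamma)$ acts as it does on disjoint copies of the full tree.

(2) If $\mathcal G$ is not the tree, it is the quotient of the tree by an infinite cyclic group acting freely. Let $v$ be finitely supported, and choose one lift of each point of its support. Let $v_t$ be the sum of $t$ consecutive translates of the lifted vector. Then
$$\|v_t\|_2^2=t\|v\|_2^2,\qquad\|\varphi(X)v_t\|_2^2=t\|\varphi(X_{\mathcal G})v\|_2^2+O(1).$$
Hence $\|\varphi(X_{\mathcal G})\|\le\max_\Sigma|\varphi|$ for every $\varphi$, which proves the claim. $\square$
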